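\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\bC}{\mathbf C}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\bF}{\mathbf F}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sE}{\mathcal E}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sL}{\mathcal L}
\newcommand{\sO}{\mathcal O}
\newcommand{\sX}{\mathcal X}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\fj}{\mathfrak j}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title[A global Torelli theorem for sextic double solids]{Sextic double solids: theta divisors and a global Torelli theorem}
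\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth double cover of $\bP^3$ branched in a sextic. We show that each twisted cubic on $X$ gives a singular point of the theta divisor of the intermediate Jacobian $J(X)$, at which the theta function starts with an explicit $10\times10$ determinant. We also find a differential equation satisfied by every tangent cone of this divisor.

As an application, we obtain the global Torelli theorem for prime Fano threefolds of genus $2$: every smooth sextic double solid is determined by its principally polarized intermediate Jacobian.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{CG72}, Clemens and Griffiths recover a cubic threefold $X$ from its principally polarized intermediate Jacobian $J(X)$. The \emph{Torelli problem} asks for which other Fano threefolds this is possible. Its categorical version replaces $J(X)$ with the Kuznetsov component $\sA_X$, a finer invariant from which $J(X)$ can be extracted \cite{Per22}.

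In this paper, we solve the Torelli problem for prime Fano threefolds of index $1$ and genus $2$. These are the \emph{sextic double solids}
\[
X=\{w^2=f(x_0,\dots,x_3)\}\subset\bP(1,1,1,1,3),\qquad \deg f=6 .
\]
Write $S=\bC[x_0,\dots,x_3]$, and let $\fj$ be the Jacobian ideal of $f$. The abelian variety $J(X)$ has dimension $52$ and cotangent space $E=S_5/\fj_5$. Our first result is an analogue for $J(X)$ of the Riemann--Kempf singularity theorem.

\begin{theorem}[= Theorem \ref{thm:kempf}]\label{intro:kempf}
Suppose that a twisted cubic $T\subset\bP^3$ lifts to $X$. Let $a_1,\dots,a_{10}$ be a basis of $S_2$, and let $b_1,\dots,b_{10}$ be a basis of the cubics containing $T$. There is a point of $J(X)$ at which the theta function equals, up to a non-zero constant and terms of order at least $11$,
\[
\det\big([a_ib_j]\big)\in\Sym^{10}E .
\]
\end{theorem}

We do not know how to recognize these points from $J(X)$ alone. The next result makes this unnecessary, because it constrains \emph{all} points of the theta divisor. A linear form $\ell$ defines a cubic tensor $c_\ell$ on $E$ by multiplication in $S/\fj$, and a projection $p_\ell\colon E\to E/\ell S_4$.

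\begin{theorem}[= Theorem \ref{thm:pde}]\label{intro:pde}
Let $X$ be a smooth sextic double solid and let $\ell$ be general. If $P(z)$ is the leading term of the theta function at any point of $J(X)$, then
\[
p_\ell\Big(\sum_{i,j,k,m}(c_\ell)_{ijk}\,(P_kP_{ijm}-P_{ij}P_{km})\,dz_m\Big)\wedge p_\ell(dP)=0\quad\text{on }\{P=0\}.
\]
\end{theorem}

Given an isomorphism $J(X)\simeq J(X')$, we substitute the determinants coming from $X$ into the equation coming from $X'$. We show that every $X$ carries enough twisted cubics for this to identify the tensors $c_\ell$ of the two threefolds. This gives our main theorem.

\begin{theorem}[= Theorem \ref{thm:torelli}]\label{intro:torelli}
Let $X$ and $X'$ be any two smooth sextic double solids. If $J(X)\simeq J(X')$ as principally polarized abelian varieties, then $X\simeq X'$.
\end{theorem}

In particular, $X$ is determined by the topological K-theory of $\sA_X$, with its Hodge structure and Euler pairing (Corollary \ref{cor:cat}).

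\subsection{Related works}
Global Torelli theorems are known for cubic threefolds \cite{CG72,Bea82}, quartic double solids \cite{Voi88,Deb90} and intersections of three quadrics \cite{Deb89}. For sextic double solids, Donagi's variational method \cite{Don83} gives a \emph{generic} Torelli theorem. The strongest form we know is \cite[Section 4]{Voi26}: a very general $X$ is determined by the isogeny class of $J(X)$. That method needs an isomorphism of Jacobians which deforms with $X$, so it does not apply to a special pair $X,X'$.

Dell, Jacovskis and Rota \cite{DJR23} prove that $\sA_X$ determines a very general sextic double solid, by recovering the Hodge structure of the branch surface. Lin and Zhang \cite{LZ23} recover the Jacobian ring from the Serre algebra of $\sA_X$; see \cite{LZ26} for recent progress on hypersurfaces. Both arguments use more of $\sA_X$ than its Hodge structure.

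We borrow several ideas. Recovering equations from tangent cones to a theta divisor is the method of Andreotti--Mayer and Green \cite{Gre84}. Constraining a Taylor coefficient of theta by its weight is familiar for sigma functions of curves \cite{BEL99}. The degeneration of $f$ to a square goes back to Clemens \cite{Cle83}, and the link between Wu classes and quadratic forms to Browder and Brown \cite{Bro72}. The Lagrangian fibration of Section \ref{sec:pde} is due to Iliev--Manivel and Markushevich \cite{IM07,Mar08}. We compactify it by the method of Sacc\`a and Liu--Liu--Xu \cite{Sac24,LLX24}. The negativity of its theta divisor parallels Sacc\`a's result for cubic fourfolds \cite{Sac23}.

Our argument leaves the following open.

\begin{question}\leavevmode
\begin{enumerate}
\item Is every polarized isomorphism $J(X)\simeq J(X')$ induced by an isomorphism $X\simeq X'$?
\item Does Theorem \ref{intro:torelli} hold for prime Fano threefolds of genus $4$?
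\end{enumerate}
\end{question}

\subsection*{Structure of the paper}
Section \ref{sec:prelim} collects facts on Jacobian rings and families of theta divisors. Sections \ref{sec:kempf} and \ref{sec:pde} prove Theorems \ref{intro:kempf} and \ref{intro:pde}. Section \ref{sec:cubics} constructs twisted cubics on an arbitrary $X$. These three sections are independent of one another, and are combined in Section \ref{sec:torelli}.

\subsection*{Notation and conventions}
We work over $\bC$. We write $\pi\colon X\to\bP^3$ for the cover, $h=-K_X$ for the hyperplane class, and $n=52$. For $\xi\in S_5$, the symbol $[\xi]$ denotes $\xi$ regarded as a linear function on $S_5^\vee$ or on $E^\vee$. The \emph{leading term} of a holomorphic function at a point is the first non-zero homogeneous term of its Taylor series. Subscripts on functions of $z$ denote partial derivatives.

\section{Preliminaries on intermediate Jacobians}\label{sec:prelim}

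\subsection{The Jacobian ring}
Let $X$ be smooth. The ring $R=S/\fj$ is Gorenstein with socle $R_{16}\simeq\bC$. Let $\Omega$ be the Euler form of $\bP(1,1,1,1,3)$. The map
\[
\xi\mapsto\omega_\xi=\Res\frac{\xi\,\Omega}{(w^2-f)^2}
\]
identifies $E=R_5$ with $H^{2,1}(X)$. Up to a non-zero constant, the derivative of the period matrix along $\dot f\in S_6$ is $(\xi_1,\xi_2)\mapsto\dot f\xi_1\xi_2\in R_{16}$ \cite{CaG80,Tu86}. For $\ell\in S_1$ put
\[
c_\ell(\xi_1,\xi_2,\xi_3)=\ell\xi_1\xi_2\xi_3\in R_{16}.
\]
By duality, $\ell\mapsto c_\ell$ is injective. Its image $\sC(X)\subset(\Sym^3E)^\vee$ consists of the functionals whose pullback to $\Sym^3S_5$ factors through $S_{15}$.

\begin{lemma}\label{lem:reconstruct}
If an isomorphism $E\simeq E'$ identifies $\sC(X)$ with $\sC(X')$, then $X\simeq X'$.
\end{lemma}

\begin{proof}
We use Donagi's symmetrizer construction. After a change of coordinates, we may assume that $c_\ell$ corresponds to $c'_\ell$ for all $\ell$. Since $R_6=R_{10}^\vee$, the kernel of $S_1\otimes R_5\to R_6$ is the kernel of $\ell\otimes\xi\mapsto c_\ell(\xi,-,-)$. We thus get an isomorphism $R_6\simeq R'_6$ compatible with multiplication by $S_1$.

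The groups $\mathrm{Tor}^S_3(R,\bC)$ and $\mathrm{Tor}^S_4(R,\bC)$ lie in degrees $15$ and $20$. Computing them with the Koszul complex on $S_1$ gives
\[
R_{j-1}=\{\psi\colon S_1\to R_j\mid \ell\psi(m)=m\psi(\ell)\text{ for all }\ell,m\in S_1\}\qquad(1\le j\le5).
\]
By descending induction, $R/R_{>6}\simeq R'/R'_{>6}$ as graded $S$-modules, so $\fj_5=\fj'_5$. Forms with the same Jacobian ideal are projectively equivalent \cite[Proposition 1.1]{Don83}.
\end{proof}

\begin{lemma}\label{lem:howe}
The kernel of $\Sym^3S_5\to S_{15}$ is spanned by the elements
\[
\big([\xi_0][\xi_2]-[\xi_1]^2\big)[\xi_j],\qquad \xi_j=\ell_0\ell_1\ell_2\,m_1^{2-j}m_2^{j}\quad(j=0,1,2),
\]
where $\ell_0,\ell_1,\ell_2,m_1,m_2\in S_1$.
\end{lemma}

\begin{proof}
The Hadamard--Howe map $\Sym^dS_3\to\Sym^3S_d$ sends $[v_1^3]\cdots[v_d^3]$ to $[v_1\cdots v_d]^3$. It is bijective for $d=3$, and hence surjective for $d\ge3$ by McKay's propagation theorem \cite{MN05,McK08}. It commutes with multiplication into $S_{3d}$. So our kernel is the image of the degree $5$ part of the ideal of the cubic Veronese threefold.

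This ideal is generated by its quadrics. They form an irreducible $\mathrm{GL}_4$-module, so they are spanned by quadrics $\rho\in\Sym^2\Sym^3\langle m_1,m_2\rangle$. The image of $[\ell_0^3][\ell_1^3][\ell_2^3]\rho$ is a cubic relation among $\xi_0,\xi_1,\xi_2$, hence a multiple of $[\xi_0][\xi_2]-[\xi_1]^2$.
\end{proof}

\subsection{Theta divisors in families}\label{ssec:families}
Fix a smooth plane sextic $s(x_0,x_1,x_2)$, let $f\in s+x_3S_5$ be general, and let $Y=X\cap\{x_3=0\}$. The affine parts of the members $f+cx_3^6$, $c\in\bC$, form a Lefschetz fibration with total space $\bC^4$. So the vanishing cycles generate $H_3(X\setminus Y,\bZ)$, and therefore its quotient $H_3(X,\bZ)$. They are conjugate, as the discriminant in $s+x_3S_5$ is irreducible. Hence they are primitive, and the monodromy over $s+x_3S_5$ is Zariski dense in the symplectic group \cite[4.4.1]{Del80}. In particular, $J(X)$ is simple for very general $f\in s+x_3S_5$.

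A \emph{nodal family} is a family of sextic double solids over a smooth base $B$ whose fibres are smooth or have one node, and whose discriminant divisor $\Delta$ is smooth. Let $\sE$ be the canonical extension to $B$ of the bundle $H^{2,1}$, and put $\lambda=c_1(\sE)$. Recall that the discriminant of $f$ has degree $500$.

\begin{lemma}\label{lem:hodge}
The map $\xi\mapsto\omega_\xi$ identifies $S_5/\fj_5$ with the fibre of $\sE$ also at points of $\Delta$.
\end{lemma}

\begin{proof}
The periods of $\omega_\xi$ grow at most logarithmically at a node, so the map extends. Let $m\ge0$ be the order of vanishing of its determinant along the discriminant in $S_6$. Take the family over $\bP^1$ in which the coefficients of $f$ are general binary quadratic forms. The source of the map is then the cokernel of $\sO(1)^4\to S_5\otimes\sO(3)$, which has degree $164$. So $\deg\sE=164+1000m$. The Arakelov inequality for rank one degenerations over $\bP^1$ \cite{JZ02} gives $2\deg\sE\le\deg\Delta=1000$. Thus $m=0$.
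\end{proof}

Symmetric theta divisors $\Theta_Q\subset J(X)$ correspond to quadratic forms $Q$ on $H_3(X,\bF_2)$ which refine the intersection form. Replacing $Q$ by $Q+\langle\gamma,-\rangle$ translates $\Theta_Q$ by $\gamma/2$. Gluing the pairs $(J(X),\Theta_Q)$ by these translations gives a torsor $\sJ$ under the relative Jacobian $J$, with a divisor $\Theta$ and a finite \'etale map $2\colon\sJ\to J$.

In a nodal family, Mumford's rank one degenerations extend $(\sJ,\Theta)$ to a projective family $\varpi\colon\sJ\to B$ with the following properties \cite{Mum83,Ale02}.
\begin{itemize}
\item The total space is smooth and the fibres are integral. The singular locus of a singular fibre is an abelian variety of dimension $n-1$, principally polarized by $\Theta$.
\item Locally on $B$, the smooth locus of $\varpi$ is the quotient of $\sE^\vee$ by the periods.
\item Let $t$ be a local equation of $\Delta$, with vanishing cycle $\gamma$. The form $Q$ is locally invariant exactly when $Q(\gamma)=1$. In that case the theta series $\theta_Q$ is $t^{1/8}$ times an equation of $\Theta$.
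\end{itemize}
Since $R\varpi_*\sO(\Theta)=\sO_B$, Grothendieck--Riemann--Roch gives Mumford's formula
\begin{equation}\label{eq:mumford}
\varpi_*(\Theta^{n+1})=(n+1)!\,\Big(\frac\lambda2-\frac\Delta{12}\Big).
\end{equation}

\section{Twisted cubics and singularities of the theta divisor}\label{sec:kempf}

Fix a twisted cubic $T\subset\bP^3$ with ideal $I$. The spaces $I_3$ and $I_5=S_2I_3$ have dimensions $10$ and $40$. For bases $a_i$ of $S_2$ and $b_j$ of $I_3$, put $P_T=\det([a_ib_j])\in\Sym^{10}I_5$.

\begin{theorem}\label{thm:kempf}
Let $X$ be smooth, and suppose that a curve $Z\subset X$ maps isomorphically onto $T$. Then there are a point $x\in J(X)$ and a constant $\kappa\ne0$ such that
\[
\theta(x+z)=\kappa P_T(z)+O(|z|^{11})\qquad(z\in E^\vee).
\]
\end{theorem}

\subsection{Setup}
We have $w|_Z=g|_T$ for a cubic $g$, so $f=g^2+r$ with $r\in I_6$. Our parameter space is therefore the affine space $U=S_3\oplus I_6$. The group $\bC^\times$ acts with weights $1,2,1$ on $g,r,w$. Let $U^\circ$ be the locus where $X$ is smooth, or has one node which does not lie over $T$. Its complement has codimension at least $2$, and it carries a nodal family.

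Let $Z'$ be the conjugate of $Z$, and let $\nu$ be the Abel--Jacobi image of $Z-Z'$. We write $\sZ,\sZ'$ for the corresponding families of curves.

\begin{lemma}\label{lem:section}
There is a $\bC^\times$-equivariant section $x$ of $\sJ$ over $U^\circ$ with $2x=\nu$.
\end{lemma}

\begin{proof}
A $3$-chain $\Gamma$ with boundary $Z-Z'$ gives a lift $\tilde\nu\in E^\vee$ of $\nu$. We look for $Q$ such that the point $\tilde\nu/2$ of $(J(X),\Theta_Q)$ defines a monodromy invariant point of $\sJ$. By Zariski's theorem, it suffices to work with the family $\sX$ over a general affine line in $U$.

Let $\Lambda_i$ be a distinguished basis of thimbles, with vanishing cycles $\gamma_i$. The chain $\Gamma$ lifts the class of $\sZ-\sZ'$ to a class $\epsilon\in H^4(\sX,X)$. By the Picard--Lefschetz formula, the $i$-th loop changes $\Gamma$ by $\pm\epsilon(\Lambda_i)\gamma_i$, and changes $Q$ by $(Q(\gamma_i)+1)\langle\gamma_i,-\rangle$. So we need $Q(\gamma_i)=1+\epsilon(\Lambda_i)$ for all $i$. Such a $Q$ exists provided that every relation $\sum k_i\gamma_i=0$ over $\bF_2$ satisfies
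\[
\sum_ik_i+\sum_{i<j}k_ik_j\langle\gamma_i,\gamma_j\rangle=\sum_ik_i\,\epsilon(\Lambda_i).
\]
Close up $\sum k_i\Lambda_i$ to a compact $4$-cycle $\Lambda$ modulo $2$. The two sides are $\Lambda^2$ and $\Lambda\cdot(\sZ-\sZ')$. Now $c(\sX)=(1+h)^4(1+3h)/(1+6h)$, so Wu's formula gives
\[
\Lambda^2\equiv\Lambda\cdot(c_1^2+c_2)=\Lambda\cdot13h^2\pmod2 .
\]
Since $\sZ+\sZ'=3h^2$, the two sides agree.

This gives $x$ away from $\Delta$. It is equivariant because $\bC^\times$ is connected. Near a point of $\Delta$ we can choose $\Gamma$ invariant, as the vanishing cycle is primitive. Then $\tilde\nu$ is holomorphic and the corresponding $Q$ is invariant, so $x$ extends.
\end{proof}

\begin{lemma}\label{lem:weight}
The theta function vanishes to order at least $10$ along $x$. Its term of degree $10$ is, up to a unit, the image of an element $P\in\Sym^{10}S_5$ which does not depend on $(g,r)$.
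\end{lemma}

\begin{proof}
Every equivariant line bundle on $U^\circ$ is some $\sO(j)$, whose invariant sections are the polynomials of weight $j$. To find $x^*\sO(\Theta)$, we take the family $\sX$ over $\bP^1$ in which $g$ and $r$ are general of degrees $1$ and $2$ in the parameter. There $\deg\lambda=164$ and $\deg\Delta=1000$.

Let $\eta$ be the class of a fibre. In K-theory, the normal bundle of $\sZ\simeq T\times\bP^1$ in $\sX$ is $N_{T/\bP^3}+\sO(3h+\eta)-\sO(6h+2\eta)$. Hence
\[
\sZ^2=-c_1(N_{T/\bP^3})(3h+\eta)+2(3h+\eta)^2=-10+36=26 .
\]
As $(\sZ+\sZ')^2=0$, we get $(\sZ-\sZ')^2=104$.

Give $\sO(\Theta)$ its usual metric
\[
\|\theta\|=(\det\operatorname{Im}\tau)^{1/4}\,e^{-\pi\,{}^t\!y(\operatorname{Im}\tau)^{-1}y}\,|\theta_Q(z,\tau)|,\qquad y=\operatorname{Im}z .
\]
Its curvature is $\lambda/2+\omega$, where $\omega$ is the flat form representing the polarization. The number $2\int\nu^*\omega$ is the square of the cohomology class of the normal function $\nu$, that is, $(\sZ-\sZ')^2$. Halving $\nu$ divides this integral by $4$. Each factor $t^{1/8}$ at a point of $\Delta$ contributes $-1/8$. Thus
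\[
\deg x^*\sO(\Theta)=\frac{164}2+\frac{104}8-\frac{1000}8=-30 .
\]

Let $k$ be at most the generic order of vanishing of theta along $x$. The term of degree $k$ is an invariant section of $\Sym^k\sE\otimes\sO(-30)$. By Lemma \ref{lem:hodge}, $\sE$ is the cokernel of $\sO(1)^4\to S_5\otimes\sO(3)$. This cokernel is locally free on the set $U'$ where $f$ is not a cone, so the section extends to $U'$.

The complement of $U'$ has codimension greater than $5$, so $H^i(U',\sO)=0$ for $1\le i\le4$. By the Koszul resolution of $\Sym^k\sE$, the section lifts to a polynomial map $U\to\Sym^kS_5$ of weight $3k-30$. Such a map is zero for $k<10$ and constant for $k=10$.
\end{proof}

\subsection{Degeneration to a curve}
Let $(g,r)$ be general. Consider the cubic surface $\Sigma=\{g=0\}$ and the curve $C=\{g=r=0\}$, with hyperplane class $H$. The curve has genus $46$ and $H^0(K_C)=S_5/gS_2$. It contains the divisor $D=T\cap\Sigma$ of degree $9$. Let $X_t$ be the double solid with parameters $(g,tr)$.

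\begin{lemma}\label{lem:limit}
There are coordinates $(z',z'')\in\bC^{46}\oplus\bC^6$ on the tangent space of $J(X_t)$, with $\bC^{46}=H^0(K_C)^\vee$, such that as $t\to0$:
\begin{enumerate}
\item the theta function centred at $x$ tends to the theta function of $C$ in $z'$, centred at $2H+D$ or at $3H-D$;
\item for a fixed constant $c\ne0$, the linear function $t\,\omega_\xi$ tends to $c\,z'(\xi|_C)$ for every $\xi\in S_5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Blow up the divisor $\{t=w-g=0\}$ in the total space $(w-g)(w+g)=tr$. The result is semistable. Its central fibre is $V_+\cup_\Sigma V_-$, where $V_+=\mathrm{Bl}_C\bP^3$ and $V_-=\bP^3$.

By the Clemens--Schmid sequence, the saturated lattice of vanishing cycles $W\subset H_3(X_t,\bZ)$ satisfies $W_\bQ\simeq H^2(\Sigma,\bQ)_{\rm prim}$. Moreover $W^\perp/W\simeq H_3(V_+)\simeq H_1(C)$, integrally because these lattices are unimodular. Choose $A$-cycles which include a basis of $W$, and let $(z',z'')$ be the normalized coordinates. The first diagonal block of the period matrix tends to the period matrix of $C$. The off-diagonal block is bounded. Up to a bounded term, the last block is $\frac{\log t}{2\pi i}$ times a positive definite matrix.

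The family $\sZ$ specializes to the strict transform of $T$ in $V_+$, which misses $V_-$. The cycle $2\sZ-3h^2+h\cdot V_+$ induces $\nu$ for $t\ne0$. Up to rational equivalence, it restricts to zero on $V_-$, and on $V_+$ to the combination of exceptional lines over the divisor $H-2D$. So it is cohomologically trivial near the central fibre. For such a cycle, the normal function extends across $t=0$, and its limit is the Abel--Jacobi invariant on the central fibre \cite{GGK10}. Hence $\nu$ has a lift $\tilde\nu$ which is holomorphic at $t=0$, and the $z'$-component of $\tilde\nu(0)$ represents $\pm(2D-H)$.

Write $x$ as the point $\tilde\nu/2$ of $(J(X_t),\Theta_Q)$. The lift $\tilde\nu$ is unique modulo $W^\perp$, so the linear form $Q|_W$ depends only on $x$. It is therefore invariant under the monodromy obtained by varying $(g,r)$, which acts on $W$ through the full Weyl group of $E_6$. The reflection representation of this group is irreducible modulo $2$, so $Q|_W=0$.

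Letting $t\to0$ in the series $\theta_Q(\tilde\nu/2+z)$, only the terms whose last six indices vanish survive. The limit is the theta function of $C$ centred at a line bundle $L$ of degree $45$, with $2L-K_C=\pm(2D-H)$. Thus $L$ differs from $2H+D$ or $3H-D$ by a point of order dividing $2$, and this point is invariant as $r$ varies. The curves $C$ then move in the complete, very ample linear system $|6H-D|$ on the simply connected surface $\mathrm{Bl}_D\Sigma$. So vanishing cycles generate $H_1(C,\bZ)$, and there is no non-zero invariant class modulo $2$. This proves (1).

For (2), use the coordinates $u=(w-g)/\sqrt t$ and $v=(w+g)/\sqrt t$ near $\Sigma$. Then $X_t$ tends smoothly to the affine conic bundle $\{uv=r\}$ over $\Sigma$. The form $t\,\xi\Omega/(w^2-f)^2$ tends to a constant multiple of
\[
\frac{\xi\,du\wedge dv\wedge\Omega_\Sigma}{(uv-r)^2},
\]
where $\Omega_\Sigma$ generates $K_\Sigma(1)$. For $\beta\in H_2(\Sigma,C)$, the circles $|u|=|v|$ over $\beta$ form a compact $3$-cycle, which deforms to $X_t$. These cycles span $W^\perp_\bQ$. Indeed, closed $\beta$ give the vanishing cycles, and in general the image of the cycle in $H_1(C)$ is $\partial\beta$. Integrating along the circles, the period of $t\,\omega_\xi$ tends to a fixed non-zero multiple of $\int_{\partial\beta}\Res_C(\xi\Omega_\Sigma/r)$. Applied to the $A$-cycles, this is (2).
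\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kempf}]
Since $T$ and $C$ are projectively normal, $H^0(C,3H-D)=I_3$. By Riemann--Roch, $H^0(C,2H+D)=S_2$. The Riemann--Kempf theorem \cite[Chapter VI]{ACGH85} says that the leading term of theta at $L\in\mathrm{Pic}^{45}(C)$ is the determinant of $H^0(L)\otimes H^0(K_C-L)\to H^0(K_C)$. So the limit in Lemma \ref{lem:limit}(1) has order exactly $10$. Its leading term is a multiple of the restriction of $P_T$ to $(gS_2)^\perp\subset S_5^\vee$. By semicontinuity, the element $P$ of Lemma \ref{lem:weight} is non-zero.

The spaces $(gS_2)^\perp$ cover $S_5^\vee$, because $\dim S_3>\dim S_2$. So $P$ is non-zero on $(gS_2)^\perp$ for general $g$. Lemma \ref{lem:limit}(2) now shows that $P=\kappa(g)P_T$ on $(gS_2)^\perp$, with $\kappa(g)\ne0$.

Let $g'$ be another general cubic, and let $z$ be a sum of evaluations at ten general points of the curve $\{g=g'=0\}$. This curve lies on no quadric and on no cubic of $I_3$, so $P_T(z)\ne0$. Hence $\kappa(g)=\kappa(g')$, and $P$ is a non-zero multiple of $P_T$.
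\end{proof}

\section{A differential equation for the theta divisor}\label{sec:pde}

Let $X$ be smooth and $\ell\in S_1$ general. Then $\fj_5\cap\ell S_4=0$. Otherwise, by a dimension count, a general member of $\fj_5$ would have a linear factor, contradicting Bertini's theorem. So the target of $p_\ell\colon E\to E/\ell S_4$ has dimension $17$. Choose linear coordinates $z_i$ on $E^\vee$ and write $c_{ijk}=c_\ell(dz_i,dz_j,dz_k)$. For a function $P(z)$, define the $E$-valued function
\[
A_\ell(P)=\sum_{i,j,k,m}c_{ijk}\,(P_kP_{ijm}-P_{ij}P_{km})\,dz_m .
\]

\begin{theorem}\label{thm:pde}
If $P$ is the leading term of the theta function at a point of $J(X)$, then
\begin{equation}\label{eq:pde}
p_\ell(A_\ell(P))\wedge p_\ell(dP)=0\quad\text{on }\{P=0\}.
\end{equation}
The same holds for the leading term of $P$ at any point of $E^\vee$.
\end{theorem}

\subsection{A Lagrangian fibration}
Take $\ell=x_3$ and put $s=f|_{x_3=0}$, so that $Y=\{w^2=s\}$ is a K3 surface. Consider all sextics
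\[
s+x_3u_1+x_3^2u_2+\dots+x_3^6u_6,\qquad u_j\in\bC[x_0,x_1,x_2]_{6-j}.
\]
A unique substitution $x_i\mapsto x_i+\alpha_ix_3$ $(i\le2)$ puts $u_1$ in a fixed complement of the partial derivatives of $s$. Dividing by the scaling of $x_3$ gives the $52$-dimensional space
\[
\overline B=\bP(1^{18},2^{15},3^{10},4^6,5^3,6).
\]
Let $B$ be the open set where $u_1\ne0$ and the threefold is smooth or has one node. It contains the point defined by $X$, its complement has codimension at least $2$, and it carries a nodal family.

The map $\dot f\mapsto\dot f/x_3$ identifies the tangent space of $B$ with $S_5/\fj_5$. By Lemma \ref{lem:hodge}, $T_B\simeq\sE$. Under this identification, $p_\ell$ is the differential of the projection $u_1\colon B\to\bP^{17}$. Put $H=\sO_{\overline B}(1)$. Then
\begin{equation}\label{eq:degrees}
\lambda=-K_B=123H,\qquad\Delta=750H,
\end{equation}
since the discriminant has weight $500\cdot6/4$ for the scaling of $x_3$.

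The form $\Omega_u=\Res\,\Omega/(x_3(w^2-f))$ spans $F^3H^3(X_u\setminus Y)$. Its residue is a fixed $2$-form $\sigma_Y$, and its derivative in the direction $\xi\in T_B$ is $\omega_\xi$. So the period lattice in $\sE^\vee=T_B^\vee$ consists of the closed forms $da_\gamma$, where $a_\gamma$ is the period of $\Omega_u$ on a lift of $\gamma\in H_3(X_u,\bZ)$. The canonical symplectic form of $T^\vee_B$ is invariant under translation by half periods. It therefore descends to the smooth locus of $\varpi\colon\sJ\to B$. That locus has complement of codimension $2$, so we obtain a symplectic form $\sigma$ on $\sJ$.

\begin{lemma}\label{lem:extend}
The form $\sigma$ extends to a smooth projective compactification of $\sJ$.
\end{lemma}

\begin{proof}
We first show that some non-zero $2$-form extends. Over $B\setminus\Delta$ we have an exact sequence of admissible variations of mixed Hodge structure
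\[
0\to H^3(X_u)\to H^3(X_u\setminus Y)\to H^2(Y)_{\rm prim}(-1)\to0 .
\]
Its connecting map, with values in $H^1(B\setminus\Delta,H^3(X_u))$, is a morphism of mixed Hodge structures \cite{Sai90}. If it killed $\sigma_Y$, then by strictness $\sigma_Y$ would lift to a flat section of $F^3$. That section would be $\Omega_u$, which is not flat.

Up to a Tate twist, the target of the connecting map is the summand of $H^2(J)$ on which multiplication by $k$ acts as $k$. Therefore $F^2W_2H^2(J)\ne0$. So a compactification of $J$, and hence one of $\sJ$, carries a holomorphic $2$-form $\sigma'\ne0$.

We claim that $\sigma'$ is a multiple of $\sigma$. By Section \ref{ssec:families}, the only invariant classes in $H^2$ of a smooth fibre are multiples of the polarization. So $\sigma'$ vanishes on the fibres, and contraction with it defines a map $\psi\colon\sE=T_B\to\sE$ on all of $B$.

Since $\sigma'$ is closed, its integrals $da_\gamma\circ\psi$ along the loops $\gamma$ are closed $1$-forms. Comparing this condition for $A$-cycles and $B$-cycles shows that $c_\ell(\psi\xi_1,\xi_2,\xi_3)$ is symmetric in the $\xi_i$. Thus $(\psi,{}^t\psi)$ is an endomorphism of the logarithmic Higgs bundle $\sE\oplus\sE^\vee$. On a general complete intersection curve in $B$ this Higgs bundle is stable, because the local system is irreducible \cite{Sim90}. So $\psi$ is a scalar, and $\sigma'$ differs from a multiple of $\sigma$ by the pullback of a $2$-form on $B$. A weighted projective space has no non-zero reflexive $2$-forms, which proves the claim.
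\end{proof}

We use the following result \cite[Theorem 1.1]{LLX24}, which builds on \cite{Sac24}. Let a quasi-projective symplectic manifold map onto an open subset of a normal projective variety, with complement of codimension at least $2$. Assume that the symplectic form extends to a smooth compactification, that the very general fibres are simple Lagrangian abelian varieties, and that the family is not isotrivial. Then the map extends to a Lagrangian fibration of a projective, $\bQ$-factorial, terminal, irreducible symplectic variety.

Let $M\to\overline B$ be such an extension of $\varpi$. By \cite[Theorems 2 and 3]{Sch20}, it is equidimensional and $M$ satisfies the Fujiki relation. For divisor classes this reads
\[
\alpha^{2n}=c_M\,(\alpha,\alpha)^n,\qquad\text{where }\ (\alpha,\beta)=\int_M\alpha\beta(\sigma\bar\sigma)^{n-1}\ \text{ and }\ c_M>0 .
\]
By equidimensionality, $M\setminus\sJ$ has codimension at least $2$. We keep the names $\Theta$ and $H$ for the corresponding $\bQ$-Cartier divisors on $M$. The divisor $\Theta$ is prime.

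\subsection{The characteristic foliation}
The Hamiltonian vector field $v$ of a local equation of $\Theta$ is tangent to $\Theta$. Multiplying the equation by a unit multiplies $v|_\Theta$ by the same unit.

\begin{proposition}\label{prop:lines}
For any three coordinates $y_0,y_1,y_2$ of $u_1$, the Wronskian $\det(v^iy_j)_{0\le i,j\le2}$ vanishes on $\Theta$. In other words, the integral curves of $v$ in $\Theta$ map into lines of $\bP^{17}$.
\end{proposition}

\begin{proof}
By \eqref{eq:mumford} and \eqref{eq:degrees}, $\varpi_*\Theta^{n+1}=-(n+1)!\,H$. So
\[
\Theta^{n+1}H^{n-1}=-(n+1)\,\Theta^nH^n\ne0 .
\]
We have $(H,H)=0$. Comparing the coefficients of $t^n$ and $t^{n-1}$ in the Fujiki relation for $\Theta+tH$ gives $(\Theta,H)\ne0$ and $(\Theta,\Theta)=-2(\Theta,H)$. The integral of $(\sigma\bar\sigma)^{n-1}$ over an effective cycle is non-negative, so $(\Theta,H)>0$. Therefore $(\Theta,\Theta+H)<0$.

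The Wronskian is a section of $\sO(3\Theta+3H)$ on $\Theta\cap M_{\rm reg}$. Since $M$ is terminal, this set has complement of codimension at least $2$ in $\Theta$. If the Wronskian were non-zero, a multiple of $\Theta+H$ would be effective on the normalization of $\Theta$. Integrating $(\sigma\bar\sigma)^{n-1}$ over that divisor would give $(\Theta,\Theta+H)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pde}]
The $A$-periods $a_i$ of $\Omega_u$ are local coordinates on $B$, and $\sigma=\sum dz_i\wedge da_i$ in normalized fibre coordinates. After rescaling $c_\ell$, we have $\partial\tau_{ij}/\partial a_k=4\pi i\,c_{ijk}$. The heat equation then reads $\partial\theta/\partial a_k=\sum c_{ijk}\theta_{ij}$. The Hamiltonian flow of $\theta$ is $\dot a_m=\theta_m$, $\dot z_k=-\partial\theta/\partial a_k$. Hence
\[
\ddot a_m=\sum_{i,j,k}c_{ijk}\,(\theta_k\theta_{ijm}-\theta_{ij}\theta_{km}).
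\]
By Proposition \ref{prop:lines}, velocity and acceleration are parallel in an affine chart of $\bP^{17}$. So on the theta divisor of $J(X)$,
\[
\big(p_\ell(A_\ell(\theta))+G(d\theta)\big)\wedge p_\ell(d\theta)=0,
\]
where the quadratic map $G$ is the second derivative of $B\to\bP^{17}$.

Let $P$ be the leading term of $\theta$ at $x$, of degree $m$. By Hurwitz's theorem, every zero of $P$ is a limit of zeros of $\varepsilon^{-m}\theta(x+\varepsilon z)$. At $x+\varepsilon z$ we have $A_\ell(\theta)=\varepsilon^{2m-4}(A_\ell(P)+O(\varepsilon))$, while $G(d\theta)=O(\varepsilon^{2m-2})$. Letting $\varepsilon\to0$ gives \eqref{eq:pde}. The same rescaling, applied to \eqref{eq:pde}, gives the last statement.
\end{proof}

\section{Twisted cubics on an arbitrary sextic double solid}\label{sec:cubics}

Let $X$ be any smooth sextic double solid. Call a twisted cubic $T\subset\bP^3$ \emph{good} if it lifts to $X$ and its ideal $I(T)$ satisfies $I(T)_5\cap\fj_5=0$.

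\begin{proposition}\label{prop:span}
Let $\Psi$ be a quartic form on $S_2$ which vanishes on $I(T)_2$ for every good $T$. Then $\Psi(\ell_0\ell_1)=0$ for all $\ell_0,\ell_1\in S_1$.
\end{proposition}

We obtain good cubics by smoothing the union of a line and a conic. The non-free rational curves of degree at most $3$ do not cover $X$ \cite[II.3]{Kol96}. Fix a surface $N\subset\bP^3$, possibly reducible, which contains their images.

Call a line $L\subset\bP^3$ \emph{tritangent} if $f|_L$ is a square. The tritangents are the images of the lines of $X$. Lines are not free, so the tritangents lie in $N$. Call $L$ \emph{special} if it is tritangent or if $f|_L$ has exactly two zeros of odd multiplicity. If $L$ is special and $L\not\subset N$, then the normalization of $\pi^{-1}(L)$ is a free rational curve of degree $2$.

The special lines in $N$ form a family of dimension at most $1$. Indeed, only a plane contains a two-dimensional family of lines, and plane sections of the smooth surface $\{f=0\}$ are reduced. Below, $\sL$ ranges over the one-dimensional components of the variety of tritangents.

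\begin{lemma}\label{lem:planes}
The planes which contain a member of some $\sL$ do not lie on a quartic surface in $(\bP^3)^\vee$.
\end{lemma}

\begin{proof}
Let $J_\sL\subset J(X)$ be the abelian subvariety generated by the curves of lines lying over $\sL$. We first show that $\sum J_\sL=J(X)$.

The pairs $(f,l)$, with $f$ smooth and $l\subset X_f$ a line, form a smooth variety of dimension $\dim S_6+1$. It is proper over the space of smooth $f$, with fibres of dimension at most $1$, so it is flat. The codifferential of the Abel--Jacobi map at $l$ is
\[
S_5\to H^0(\sO_l(5))\to H^1(N_{l/X}(-1)),
\]
where the second map is the coboundary of the normal bundle sequence \cite[Section 2]{Wel81}. It is surjective, since $l$ has normal bundle $\sO(1)^2\oplus\sO(3)$ in $\bP(1,1,1,1,3)$. So the lines give a non-zero effective $1$-cycle on $J(X)$, which generates $J(X)$ when $J(X)$ is simple. An effective $1$-cycle generates if and only if the alternating form it defines on $H^1$ is non-degenerate. This condition is locally constant in $f$, so it always holds.

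Suppose that a quartic as in the statement exists. Let $G$ be an irreducible component of it, of degree $d$. Let $J_G$ be the sum of the $J_\sL$ over those $\sL$ whose dual lines sweep out $G$. We show that $\dim J_G\le10d$. This gives the contradiction $52\le40$.

First let $\sL$ be any component of Pl\"ucker degree $e\le4$. Its geometric genus is at most $3$. The double cover of $\sL$ by lines of $X$ ramifies only at lines contained in $\{f=0\}$, and $\sL$ has at most $6e$ of these. The covering involution acts as $-1$ on $J(X)$, so $\dim J_\sL\le3+3e$.

If $d=3$ or $4$, then $G$ has at most one ruling, of degree $d$. If $d=2$, it has at most two, of degree $2$. The bound follows in these cases. If $d=1$, the lines in question pass through a point $o$. When $f(o)=0$, they lie in the pencil of tangent lines at $o$, and the bound follows again. Otherwise, take $o=(0:0:0:1)$ and complete the square:
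\[
f=g^2+r_4x_3^2+r_5x_3+r_6,\qquad r_j\in\bC[x_0,x_1,x_2]_j .
\]
The tritangents through $o$ are given by $r_4=r_5=r_6=0$. The curves in this locus have total degree at most $6$, hence total genus at most $10$. The double cover splits over them as $w=\pm g$. Thus $\dim J_G\le10$.
\end{proof}

Now let $L$ be a general member of some $\sL$, and let $\Pi=\{\ell_0=0\}$ be a general plane containing $L$. As $L\not\subset\{f=0\}$, the sextic curve $D=\Pi\cap\{f=0\}$ is smooth.

\begin{lemma}\label{lem:bitangents}
The special lines of $\Pi$ which are not contained in $N$ do not lie on a quartic curve in $\Pi^\vee$.
\end{lemma}

\begin{proof}
We first show that the special lines in $\Pi\cap N$ are concurrent. Such a line $L'\ne L$ moves with $\Pi$. So it belongs to a one-dimensional component of the family of special lines in $N$, all of whose members meet $L$. Since $L$ is general, $L'$ meets every member of $\sL$. If these members are concurrent or coplanar, then $L'$ passes through their common point or lies in their plane. The latter is impossible, as that plane meets $\Pi$ only in $L$. Otherwise $\sL$ has three pairwise skew members. Their transversals are pairwise disjoint, so there is at most one such $L'$.

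It therefore suffices to show that the special lines of $\Pi$ do not lie on a quintic curve. The dual curve $D^\vee$ has degree $30$ and geometric genus $10$, so its total $\delta$-invariant is $396$. A line meeting $D$ with multiplicities $e_i$ gives a point of $D^\vee$ of multiplicity $m=\sum(e_i-1)\le5$. The branches there have types $(e_i-1,e_i)$ and distinct tangents, so its $\delta$-invariant is $\binom m2\le2m$.

The only non-special lines with $m\ge2$ have type $(3,1,1,1)$, and $D$ has at most $72$ flexes. Hence the special lines satisfy $\sum m\ge(396-72)/2=162$. This exceeds $5\cdot30$, and we conclude by B\'ezout's theorem.
\end{proof}

\begin{lemma}\label{lem:smoothing}
Let $L'\subset\Pi$ be a special line not contained in $N$, and let $\ell_1\in S_1$ vanish on $L'$. Then $\ell_0\ell_1$ is a limit of quadrics which contain good twisted cubics.
\end{lemma}

\begin{proof}
Attach the normalization of $\pi^{-1}(L')$ to a line $l$ over $L$, at a point over $L\cap L'$. This gives a stable map of genus $0$ and degree $3$. Its deformations have dimension at least $-K_X\cdot3l=3$. The reducible ones have dimension at most $2$: the lines move in dimension $1$, and the deformations of a free conic which meet a given line move in dimension at most $1$. So there is a family of dimension at least $3$ of irreducible deformations $Z$. Their images in $\bP^3$ are close to $L\cup L'$, hence are not lines. They are therefore cubic curves, and they are not contained in $N$.

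Suppose that the general image is planar. The plane is close to $\Pi$, so its preimage is a K3 surface, on which rational curves do not move. Hence the planes which occur are dense in $(\bP^3)^\vee$. But the usual Noether--Lefschetz monodromy argument shows that a very general member of $|h|$ has Picard group $\bZ h$. It then contains no curve of odd degree, a contradiction. So a general $Z$ maps isomorphically onto a twisted cubic $T$.

The curve $Z$ is free, so $N_{Z/X}$ is nef of degree $1$, and $H^0(T_X(-h)|_Z)=0$. If a derivative $\partial_vf$ vanished on $T$ for some $v\ne0$, then $\partial_v$ would be a non-zero section of this bundle. Hence $T$ is good.

Let $T_0$ be a flat limit of these cubics, with cycle $L+2L'$. By \cite{PS85}, it lies on exactly three independent quadrics, and there are two cases. In the first, $T_0$ is arithmetically Cohen--Macaulay. It then has no embedded points, so its ideal contains $I(L)\cap I(L')^2$. In the second, $T_0$ is a plane cubic with an embedded point $o$ at a singular point. Then the plane is $\Pi$, we have $o\in L'$, and the ideal contains $\ell_0I(o)$. In both cases $\ell_0\ell_1\in I(T_0)_2=\lim I(T)_2$.
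\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:span}]
Let $\ell_0$ be as above, and write $S_1=\bC\ell_0\oplus V$. The coefficients of $\Psi(\ell_0(c\ell_0+v))$, as a polynomial in $c$, are forms of degree at most $4$ in $v\in V$. By Lemma \ref{lem:smoothing}, they vanish at the special lines of $\Pi$ not contained in $N$. By Lemma \ref{lem:bitangents}, they are zero. So for every $\ell_1$, the quartic $\ell_0\mapsto\Psi(\ell_0\ell_1)$ vanishes on the planes of Lemma \ref{lem:planes}. Hence it is zero.
\end{proof}

\section{The global Torelli theorem}\label{sec:torelli}

For $a,b\in S_2$ and $g,g'\in S_3$, put
\[
q(a,b;g,g')=[ag][bg']-[ag'][bg]\in\Sym^2S_5 .
\]

\begin{lemma}\label{lem:corank}
Let $T$ be a twisted cubic with ideal $I$. For general $a,b\in S_2$ and $g,g'\in I_3$, the quadric $q(a,b;g,g')$ has rank $4$. Up to a scalar, it is the leading term of $P_T$ at some point of $S_5^\vee$.
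\end{lemma}

\begin{proof}
The elliptic quartic $D=\{a=b=0\}$ misses $T$. So $a$ and $b$ restrict to coprime binary sextics on $T$, and $I_3\cap(a,b)=0$. This gives the rank. Put $V_j=H^0(\sO_D(j))$, of dimension $4j$. Then $I_3\subset V_3$ and $V_2=S_2/\langle a,b\rangle$.

For general $z\in V_5^\vee$, the pairing $V_2\times I_3\to\bC$ has rank $8$, as one sees from a sum of evaluations at eight general points. Let $K(z)\subset I_3$ be its kernel. The matrix defining $P_T$ has corank $2$ at $z$, with kernels $\langle a,b\rangle$ and $K(z)$. So the leading term of $P_T$ at $z$ is the determinant on these kernels. It remains to show that $z\mapsto K(z)$ dominates $\Gr(2,I_3)$.

Let $K\subset V_3$ be a pencil with base divisor $F$. By the base point free pencil trick, the kernel of $K\otimes V_2\to V_5$ has dimension $e=h^0(\sO_D(F)(-1))$. So the $z$ which annihilate $KV_2$ form a space of dimension $4+e$.

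If $e>0$, then either $\deg F=4+e$, or $e=1$ and $F\in|\sO_D(1)|$. In each case the pencils form an irreducible family of dimension $16-e$ whose members span $V_3$. Those contained in $I_3$ thus depend on at most $15-e$ parameters. They account for a set of $z$ of dimension at most $19$. So $K(z)$ has $e=0$ for general $z$. The pairs $(K,z)$ with $e=0$ and $z(KV_2)=0$ form a vector bundle over an open subset of $\Gr(2,I_3)$. The locus in it where $K=K(z)$ is open and non-empty, hence dominates $\Gr(2,I_3)$.
\end{proof}

\begin{theorem}\label{thm:torelli}
Let $X$ and $X'$ be smooth sextic double solids with $J(X)\simeq J(X')$ as principally polarized abelian varieties. Then $X\simeq X'$.
\end{theorem}

\begin{proof}
The isomorphism identifies $E$ with $E'$, and the theta divisors up to translation. Choose a general linear form for $X'$. Let $c$, $p$ and $A$ be the associated cubic, projection and operator of Section \ref{sec:pde}. We regard $c$ and $p$ as defined on $S_5$, through the quotient $S_5\to E$ belonging to $X$.

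For a quadric $q$, the function $A(q)$ is constant. So $\Phi(q)=p(A(q))$ is a vector-valued quadratic form on $\Sym^2S_5$.

\emph{Step 1: if $T$ is a good cubic for $X$, then $\Phi(q(a,b;g,g'))=0$ for all $a,b\in S_2$ and $g,g'\in I(T)_3$.}

We may take $a,b,g,g'$ general. Since $T$ is good, $E^\vee\to I(T)_5^\vee$ is surjective. By Theorem \ref{thm:kempf} and Lemma \ref{lem:corank}, $P_T|_{E^\vee}$ is a leading term of theta, and $q=q(a,b;g,g')$ is a leading term of $P_T|_{E^\vee}$. Theorem \ref{thm:pde}, applied to $X'$, gives
\[
\Phi(q)\wedge p(dq)=0\quad\text{on }\{q=0\}.
\]
The values of $dq$ on this quadric span $\langle ag,ag',bg,bg'\rangle$. The products $ag$ span $I(T)_5$, whose image under $p$ has dimension at least $40-35$. So $p(ag)$ and $p(bg')$ are independent, and $\Phi(q)=0$.

\emph{Step 2: $\Phi(q)=0$ for all the quadrics $q=[\xi_0][\xi_2]-[\xi_1]^2$ of Lemma \ref{lem:howe}.}

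Fix $\ell_2,m_1,m_2\in S_1$, and for $k\in S_2$ put
\[
\Psi(k)=\Phi\big(q(\ell_2m_1,\ell_2m_2;km_1,km_2)\big).
\]
This is quartic in $k$. By Step 1, it vanishes on $I(T)_2$ for all good $T$. By Proposition \ref{prop:span}, $\Psi(\ell_0\ell_1)=0$, which is the claim.

\emph{Step 3: $c\in\sC(X)$.}

For general $\ell_i$ and $m_i$, the vectors $p(\xi_0),p(\xi_1),p(\xi_2)$ are independent. To see this, specialize to $\ell_0=\ell_1=\ell_2=m_1$. If the vectors were always dependent, the map $m\mapsto p(m^5)$ from $\bP^3$ to $\bP^{16}$ would send general lines into lines. Its image would then be dense in a linear space of dimension at most $3$. This is absurd, because fifth powers span $S_5$.

Up to a non-zero constant,
\[
\Phi(q)=c(q[\xi_2])\,p(\xi_0)-2c(q[\xi_1])\,p(\xi_1)+c(q[\xi_0])\,p(\xi_2).
\]
So Step 2 gives $c(q[\xi_j])=0$ for general parameters, and hence for all of them. By Lemma \ref{lem:howe}, $c$ factors through $S_{15}$.

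We have shown that a general element of $\sC(X')$ lies in $\sC(X)$. Both spaces have dimension $4$, so they are equal. By Lemma \ref{lem:reconstruct}, $X\simeq X'$.
\end{proof}

Finally, let $\sA_X=\langle\sO_X\rangle^\perp\subset\mathrm{D^b}(X)$ be the Kuznetsov component.

\begin{corollary}\label{cor:cat}
For smooth sextic double solids $X$ and $X'$, the following are equivalent:
\begin{enumerate}
\item $X\simeq X'$;
\item there is an equivalence $\sA_X\simeq\sA_{X'}$ of Fourier--Mukai type;
\item there is a Hodge isometry $\mathrm K_1^{\rm top}(\sA_X)\simeq\mathrm K_1^{\rm top}(\sA_{X'})$;
\item $J(X)\simeq J(X')$ as principally polarized abelian varieties.
\end{enumerate}
\end{corollary}

\begin{proof}
Clearly (1) implies (2). By \cite[Section 5]{Per22}, the Hodge structure and the Euler pairing on $\mathrm K_1^{\rm top}(\sA_X)$ are Fourier--Mukai invariants, and they define the principally polarized variety $J(X)$. So (2) implies (3), and (3) implies (4). By Theorem \ref{thm:torelli}, (4) implies (1).
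\end{proof}

\end{document}
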